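\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\qc}{\mathrm{qc}}
\newcommand{\xx}{\mathrm{x}}

\begin{document}

\title[Perfect strategies for coding games]{Perfect strategies for coding games and the Lov\'asz number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that the entanglement-assisted zero-error capacity of a classical channel is given by the Lov\'asz number of its confusability graph. In fact, the Lov\'asz number is not bounded by any function of this capacity: we exhibit graphs of capacity less than $15$ and arbitrarily large Lov\'asz number. The bound on the capacity holds for all shared states, including those of the commuting operator model. It comes from a necessary condition for an arbitrary non-signalling game to have a perfect strategy, expressed through a trace norm analogue of the Haemers bound. We show that this parameter is additive, multiplicative and monotone under entanglement-assisted homomorphisms. We deduce that the entanglement-assisted capacity is neither multiplicative under strong products nor additive under disjoint unions, and that the Lov\'asz bound for entanglement-assisted source coding is not tight.
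\end{abstract}

\maketitle

\section{Introduction}

Entanglement allows two separated parties to win with certainty games that they cannot always win classically. For many games, the perfect strategies are governed by traces. Lupini, Man\v{c}inska, Paulsen, Roberson, Scarpa, Severini, Todorov and Winter \cite{lmp} proved this for \emph{imitation games}, in which each player's answer can be recovered from the answers of the other. The perfect quantum commuting strategies of such a game come from traces on a C*-algebra, and its perfect quantum strategies come from maximally entangled states. Outside this class there is no such reduction: Lalonde \cite{lalonde} recently found a game that can be won perfectly, but not with a maximally entangled state (see also \cite{mancinska}).

Zero-error communication gives rise to a basic family of games that are not imitation games. A noisy classical channel has a confusability graph $G$, and its zero-error capacity is the logarithm of the Shannon capacity $\Theta(G)$ \cite{shannon}. Shared entanglement can increase both the number of messages sent in one use of the channel \cite{clmw} and the asymptotic rate \cite{lmmor}. This leads to the \emph{entanglement-assisted capacity} $\Theta^*(G)$. Beigi \cite{beigi} and Duan, Severini and Winter \cite{dsw} showed that the Lov\'asz bound \cite{lovasz} survives:
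$$\Theta(G)\leq\Theta^*(G)\leq\vartheta(G).$$
These works raised the question whether $\Theta^*(G)=\vartheta(G)$ for every graph; see \cite{lz} for a discussion of this conjecture. A positive answer would give the Lov\'asz number an operational meaning and make the capacity efficiently computable. Wang and Duan \cite{wd} refuted the analogous statement for quantum channels. For classical channels the question has, to our knowledge, remained open.

The difficulty is to find an upper bound that holds for arbitrary shared states, passes to graph powers, and can be smaller than $\vartheta$. Schrijver's variant of $\vartheta$ bounds the one-shot quantity \cite{cmrssw}, but it is not submultiplicative. In the classical theory, the role is played by the rank bound of Haemers \cite{haemers} and its fractional version \cite{blasiak,bc}. Over finite fields these bounds are violated by entanglement \cite{lmmor}. Over $\bb{C}$, they were shown by Li and Zuiddam \cite{lz} to hold for projective measurements on maximally entangled states, and Gao, Gribling and Li \cite{ggl} extended this to tracial strategies. Both arguments use a trace to count dimensions. Li and Zuiddam concluded that either the conjecture fails or such strategies do not attain the capacity.

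In this paper we show that the conjecture fails, and by an unbounded margin. We construct graphs $G_n$, $n\in\bb{N}$, with
\begin{equation}\label{eq_main}
\Theta^*(G_n)\leq 9+4\sqrt2<15 \qquad\mbox{and}\qquad \vartheta(G_n)>2^{(n-1)/4}.
\end{equation}
The first inequality remains true for quantum commuting strategies.

Section \ref{s_prel} fixes notation and describes channel and source coding as games. In Section \ref{s_rep}, we define a graph parameter $\hh$ by replacing the ranks in the fractional Haemers bound with trace norms. We prove that $\hh$ belongs to the entanglement-assisted asymptotic spectrum of graphs, whose only element exhibited in \cite{lz} is $\vartheta$. In Section \ref{s_games}, we use $\hh$ to give a necessary condition for an arbitrary game to have a perfect quantum commuting strategy. A triangularisation in the commutant of Alice's measurements takes the place of the trace. It follows that $\Theta^*\leq\hh$.

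In Section \ref{s_graphs}, we first note that two well-known strongly regular graphs, on $112$ and $275$ vertices, are already counterexamples to the conjecture. We then prove (\ref{eq_main}) for a Cayley graph $G_n$ of $GL_{n+2}(\bb{F}_2)$. Section \ref{s_cons} contains the consequences for combinations of channels and for source coding.

\section{Preliminaries}\label{s_prel}

We use the terminology of \cite{lmp}. A \emph{non-signalling game} $\cl G=(X,Y,A,B,\lambda)$ consists of finite question sets $X,Y$ and answer sets $A,B$, for Alice and Bob respectively, and a rule function $\lambda:X\times Y\times A\times B\to\{0,1\}$. A \emph{perfect $\qc$-strategy} is given by a unit vector $\xi$ in a Hilbert space $\cl H$ and projection-valued measures $(P_{x,a})_{a\in A}$, $x\in X$, and $(Q_{y,b})_{b\in B}$, $y\in Y$, on $\cl H$, such that each $P_{x,a}$ commutes with each $Q_{y,b}$ and
\begin{equation}\label{eq_perfect}
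P_{x,a}Q_{y,b}\xi=0 \quad\mbox{whenever } \lambda(x,y,a,b)=0.
\end{equation}
Perfect $\xx$-strategies are also defined for the local, quantum (finite dimensional), quantum spatial and quantum approximate classes. The corresponding sets of correlations satisfy
$$\cl C_{\rm loc}\subseteq\cl C_{\rm q}\subseteq\cl C_{\rm qs}\subseteq\cl C_{\rm qa}\subseteq\cl C_{\qc},$$
so an obstruction to perfect $\qc$-strategies applies to all of these classes.

We write $\Tr$ for the unnormalised trace on $M_d$ and $\|\cdot\|_1$ for the trace norm. Inner products are linear in the first variable, logarithms are to base $2$, and $[m]=\{1,\dots,m\}$.

Graphs are finite, simple and non-empty, and $\overline G$ is the complement of $G$. We write $u\simeq v$ if the vertices $u$ and $v$ are equal or adjacent. Thus $u\not\simeq v$ means that they are distinct and non-adjacent. In the strong product $G\boxtimes H$ we have $(g,h)\simeq(g',h')$ precisely when $g\simeq g'$ and $h\simeq h'$. We denote by $G\sqcup H$ the disjoint union, by $kG$ the disjoint union of $k$ copies of $G$, and by $\alpha(G)$ the independence number. We write $G\leq H$ if there is a map $f:V(G)\to V(H)$ such that $u\not\simeq v$ implies $f(u)\not\simeq f(v)$.

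We need the following properties of the Lov\'asz number \cite{lovasz,knuth}.
\begin{itemize}
\item[(L1)] $\vartheta$ is additive under $\sqcup$, multiplicative under $\boxtimes$ and monotone under $\leq$. If $G$ is vertex transitive, then $\vartheta(G)\vartheta(\overline G)=|V(G)|$.
\item[(L2)] If $(\eta_v)_{v\in V(G)}$ are unit vectors, orthogonal for adjacent vertices, and $\xi$ is a unit vector, then $\sum_v|\langle\xi,\eta_v\rangle|^2\leq\vartheta(G)$.
\item[(L3)] If $T$ is a non-zero real symmetric matrix with $T_{u,v}=0$ whenever $u\simeq v$, then $\vartheta(G)\geq1-\mu_{\max}/\mu_{\min}$, where $\mu_{\max}$ and $\mu_{\min}$ are the extreme eigenvalues of $T$.
\end{itemize}

Let $G$ be a graph with vertex set $V$, and set $\cl Y=\{\{u,v\}:u\simeq v\}$. In the \emph{channel game} for $m$ messages, Alice receives $i\in[m]$ and answers with $v\in V$, while Bob receives $y\in\cl Y$ and answers with $j\in[m]$. They lose precisely when $v\in y$ and $j\neq i$. Let $\alpha^*_{\xx}(G)$ be the largest $m$ for which this game has a perfect $\xx$-strategy, and set
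$$\Theta^*_{\xx}(G)=\sup_{\ell\in\bb{N}}\alpha^*_{\xx}(G^{\boxtimes\ell})^{1/\ell}.$$
Then $\Theta^*_{\rm loc}=\Theta$. The number $\alpha^*_{\rm q}(G)$ is the largest number of messages that can be sent without error, using entanglement, through one use of any channel with confusability graph $G$ \cite{clmw}. Hence $\Theta^*_{\rm q}=\Theta^*$.

In the \emph{source game} for $k$ messages, Alice receives $v\in V$ and answers with $c\in[k]$, while Bob receives $(c',y)\in[k]\times\cl Y$ and answers with $v'\in V$. They lose precisely when $c=c'$, $v\in y$ and $v'\neq v$. Let $\chi^*_{\xx}(G)$ be the least $k$ for which this game has a perfect $\xx$-strategy, and set
$$R^*_{\xx}(G)=\inf_{\ell\in\bb{N}}\frac1\ell\log\chi^*_{\xx}(G^{\boxtimes\ell}).$$
For $\xx={\rm q}$, these are the entangled chromatic number and the entangled Witsenhausen rate of \cite{bblps}, where it is shown that $R^*_{\rm q}(G)\geq\log\vartheta(\overline G)$.

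Following \cite{cmrssw,lz}, we write $G\leq_*H$ if there exist a density matrix $\rho$ and positive matrices $\rho_g^h$, $g\in V(G)$, $h\in V(H)$, such that $\sum_h\rho_g^h=\rho$ for every $g$, and
$$\rho_g^h\rho_{g'}^{h'}=0\quad\mbox{whenever } g\not\simeq g' \mbox{ and } h\simeq h'.$$
This says that there is an entanglement-assisted homomorphism from $\overline G$ to $\overline H$. Clearly, $G\leq H$ implies $G\leq_*H$.

\section{Contractive representations of graphs}\label{s_rep}

\begin{definition}\label{d_h}
A \emph{contractive representation} of a graph $G$ consists of a matrix $\omega\in M_d$ and contractions $C_v\in M_d$, $v\in V(G)$, for some $d\in\bb{N}$, such that
\begin{itemize}
\item[(a)] $\Tr(C_v\omega)=1$ for every $v\in V(G)$;
\item[(b)] $C_u\omega C_v=0$ whenever $u\not\simeq v$.
\end{itemize}
We let $\hh(G)$ be the infimum of $\|\omega\|_1$ over all contractive representations of $G$.
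\end{definition}

Condition (a) gives $\hh(G)\geq1$. Taking $\omega=I$ and letting the $C_v$ be the diagonal matrix units, we get $\hh(G)\leq|V(G)|$. The contractions are not required to be self-adjoint. On the other hand, \emph{we may always assume that $\omega$ is positive}: if $\omega=W|\omega|$ with $W$ unitary, then $(|\omega|,(C_vW)_v)$ is again a contractive representation.

Condition (b) is the one that underlies the fractional Haemers bound, which compares the rank of $\omega$ with the ranks of the blocks $C_v\omega C_v$. The proof of part (ii) below follows the plan used for that bound by Bukh and Cox \cite{bc}.

\begin{theorem}\label{th_spec}
We have $\hh(K_1)=1$ and, for all graphs $G$ and $H$,
\begin{itemize}
\item[(i)] $\hh(G\sqcup H)=\hh(G)+\hh(H)$;
\item[(ii)] $\hh(G\boxtimes H)=\hh(G)\hh(H)$;
\item[(iii)] if $G\leq_*H$, then $\hh(G)\leq\hh(H)$.
\end{itemize}
\end{theorem}

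\begin{proof}
The first claim follows from the bounds $1\leq\hh(G)\leq|V(G)|$. The inequalities ``$\leq$'' in (i) and (ii) follow by taking direct sums and tensor products of representations.

(i) Let $(\omega,(C_v)_v)$ represent $G\sqcup H$, with $\omega\geq0$. Let $F$ be the projection onto the span of the ranges of $\omega^{1/2}C_v$, $v\in V(G)$. Set
$$\omega_1=\omega^{1/2}F\omega^{1/2},\qquad\omega_2=\omega^{1/2}(I-F)\omega^{1/2}.$$
For $v\in V(G)$ we have $\omega_1C_v=\omega C_v$. For $u\in V(H)$, condition (b) gives $C_u\omega^{1/2}F=0$, and so $C_u\omega_2=C_u\omega$. Therefore $(\omega_1,(C_v)_{v\in V(G)})$ represents $G$ and $(\omega_2,(C_u)_{u\in V(H)})$ represents $H$. Since $\omega_1$ and $\omega_2$ are positive with sum $\omega$, we obtain $\hh(G)+\hh(H)\leq\|\omega\|_1$.

(ii) Let $(\omega,(C_{g,h})_{g,h})$ represent $G\boxtimes H$. For $g\in V(G)$, let $L_g$ (resp.\ $R_g$) be the projection onto the span of the ranges of $C_{g,h}$ (resp.\ $C_{g,h}^*$), $h\in V(H)$. Since $C_{g,h}=L_gC_{g,h}R_g$, the pair $(R_g\omega L_g,(C_{g,h})_h)$ represents $H$. Thus $\|R_g\omega L_g\|_1\geq\hh(H)$, and there is a contraction $D_g$ with $\Tr(D_gR_g\omega L_g)=\hh(H)$. Put $C_g=L_gD_gR_g$, so that $\Tr(C_g\omega)=\hh(H)$.

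If $g\not\simeq g'$, then $C_{g,h}\omega C_{g',h'}=0$ for all $h,h'$. Hence $R_g\omega L_{g'}=0$, and so $C_g\omega C_{g'}=0$. It follows that $(\omega/\hh(H),(C_g)_g)$ represents $G$, which gives $\hh(G)\hh(H)\leq\|\omega\|_1$.

(iii) Let $\rho$ and $\rho_g^h$ witness that $G\leq_*H$. After restricting to the support of $\rho$, we may assume that $\rho$ is invertible. Set $E_g^h=\rho^{-1/2}\rho_g^h\rho^{-1/2}$. Then $\sum_hE_g^h=I$, and $E_g^h\rho E_{g'}^{h'}=0$ whenever $g\not\simeq g'$ and $h\simeq h'$. Given a representation $(\omega,(C_h)_h)$ of $H$, let
$$\omega'=\omega\otimes\rho,\qquad C_g'=\sum_hC_h\otimes E_g^h.$$
The matrix $C_g'$ is the compression of $\bigoplus_hC_h\otimes I$ by the column isometry $(I\otimes(E_g^h)^{1/2})_h$, so it is a contraction. Moreover, $\Tr(C_g'\omega')=\sum_h\Tr(\rho_g^h)=1$. If $g\not\simeq g'$, then every term of
$$C_g'\omega'C_{g'}'=\sum_{h,h'}C_h\omega C_{h'}\otimes E_g^h\rho E_{g'}^{h'}$$
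vanishes: the first factor is zero if $h\not\simeq h'$, and the second is zero if $h\simeq h'$. Thus $(\omega',(C'_g)_g)$ represents $G$, and $\|\omega'\|_1=\|\omega\|_1$.
\end{proof}

Theorem \ref{th_spec} states that $\hh$ is an element of the entanglement-assisted asymptotic spectrum in the sense of \cite{lz}. All our estimates of $\hh$ come from the next proposition.

\begin{proposition}\label{p_iso}
Let $G$ be a graph and $0<a<1$. Suppose that $V_v:\bb{C}^r\to\bb{C}^d$, $v\in V(G)$, are isometries such that $V_u^*V_v=aI$ whenever $u\not\simeq v$. Then
$$\hh(G)\leq\frac{\big(\sqrt{d/r}+\sqrt a\big)^2}{1-a}.$$
\end{proposition}

\begin{proof}
Let $\kappa=d/r$ and $s=\sqrt\kappa/(\sqrt\kappa+\sqrt a)$. Define isometries $B_v:\bb{C}^r\to\bb{C}^d\oplus\bb{C}^r$ and a matrix $\omega\in M_{d+r}$ by
$$B_v=\begin{pmatrix}\sqrt s\,V_v\\ \sqrt{1-s}\,I_r\end{pmatrix},\qquad
\omega=\frac1{r(1-a)}\begin{pmatrix}\frac1sI_d&0\\0&-\frac a{1-s}I_r\end{pmatrix}.$$
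Then
$$B_u^*\omega B_v=\frac{V_u^*V_v-aI_r}{r(1-a)}.$$
This matrix is zero if $u\not\simeq v$, and has trace $1$ if $u=v$. Hence $(\omega,(B_vB_v^*)_v)$ is a contractive representation of $G$. Finally,
$$(1-a)\|\omega\|_1=\frac\kappa s+\frac a{1-s}=(\sqrt\kappa+\sqrt a)^2. \qedhere$$
\end{proof}

\section{Perfect strategies for general games}\label{s_games}

In this section, $\cl G=(X,Y,A,B,\lambda)$ is an arbitrary non-signalling game.

\begin{definition}\label{d_dist}
Two pairs $(x,a),(x',a')\in X\times A$ are \emph{distinguishable} if there exists $y\in Y$ such that no $b\in B$ satisfies $\lambda(x,y,a,b)=\lambda(x',y,a',b)=1$. The graph $\Gamma(\cl G)$ has vertex set $X\times A$. Two distinct vertices $(x,a)$ and $(x',a')$ are adjacent if $x=x'$ or if they are distinguishable.
\end{definition}

The definition of an imitation game \cite[Definition 4.1]{lmp} requires $(x,a)$ and $(x,a')$ to be distinguishable whenever $a\neq a'$, and likewise for Bob. The channel game of a graph with at least two vertices fails this requirement, because Bob's answer $i$ is compatible with every answer of Alice to the question $i$. The following lemma isolates a step of the proof of \cite[Theorem 5.1]{lmp} that is valid for all games.

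\begin{lemma}\label{l_orth}
Let $(\xi,(P_{x,a}),(Q_{y,b}))$ be a perfect $\qc$-strategy for $\cl G$, and let $\cl A$ be the unital $*$-algebra generated by the projections $P_{x,a}$. If $(x,a)$ and $(x',a')$ are distinguishable, then
$$\langle zP_{x',a'}\xi,P_{x,a}\xi\rangle=0,\qquad z\in\cl A.$$
\end{lemma}

\begin{proof}
Choose $y$ as in Definition \ref{d_dist}, and let $Q$ be the sum of those $Q_{y,b}$ for which $\lambda(x,y,a,b)=1$. By (\ref{eq_perfect}), we have $QP_{x,a}\xi=P_{x,a}\xi$ and $QP_{x',a'}\xi=0$. The claim follows since the projection $Q$ commutes with $z$.
\end{proof}

The next lemma replaces dimension counting. The vector in it need not be tracial.

\begin{lemma}\label{l_tri}
Let $\cl N$ be a unital $*$-algebra of bounded operators on a Hilbert space $\cl K$, let $\Psi\in\cl K$, and let $D_1,\dots,D_m\in\cl N$ be contractions. Suppose that
$$\langle ZD_j\Psi,D_i^*\Psi\rangle=0,\qquad Z\in\cl N,\ j<i.$$
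Then $\sum_{i=1}^m|\langle D_i\Psi,\Psi\rangle|\leq\|\Psi\|^2$.
\end{lemma}

\begin{proof}
Let $F_0=0$, and let $F_i$ be the projection onto the closure of $\cl ND_1\Psi+\dots+\cl ND_i\Psi$. The projections $F_i$ increase with $i$ and commute with $\cl N$. We have $F_iD_i\Psi=D_i\Psi$ and, by assumption, $F_{i-1}D_i^*\Psi=0$. The second identity gives
$$\langle F_{i-1}D_i\Psi,\Psi\rangle=\langle D_iF_{i-1}\Psi,\Psi\rangle=\langle\Psi,F_{i-1}D_i^*\Psi\rangle=0.$$
Setting $E_i=F_i-F_{i-1}$, we obtain
$$\langle D_i\Psi,\Psi\rangle=\langle E_iD_i\Psi,\Psi\rangle=\langle D_iE_i\Psi,E_i\Psi\rangle.$$
Thus $|\langle D_i\Psi,\Psi\rangle|\leq\|E_i\Psi\|^2$. Since the projections $E_i$ are mutually orthogonal, the result follows by summing over $i$.
\end{proof}

\begin{theorem}\label{th_game}
If $\cl G$ has a perfect $\qc$-strategy, then $\hh(\Gamma(\cl G))=|X|$.
\end{theorem}

\begin{proof}
The map $(x,a)\mapsto x$ shows that $\Gamma(\cl G)\leq|X|K_1$. By Theorem \ref{th_spec}, $\hh(\Gamma(\cl G))\leq|X|$.

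For the reverse inequality, fix a perfect strategy on $\cl H$, with $\cl A$ as in Lemma \ref{l_orth}. Let $(\omega,(C_{x,a}))$ be a contractive representation of $\Gamma(\cl G)$ in $M_d$, with $\omega\geq0$. Regard $M_d$ as a Hilbert space with $\langle S,S'\rangle=\Tr(S'^*S)$, and write $R(C)$ for the operator $S\mapsto SC$. Then $R(C)^*=R(C^*)$ and $\|R(C)\|=\|C\|$. On $\cl K=M_d\otimes\cl H$, let $\cl N$ be the unital $*$-algebra spanned by the operators $R(C)\otimes z$ with $C\in M_d$ and $z\in\cl A$. Set
$$\Psi=\omega^{1/2}\otimes\xi,\qquad D_x=\sum_{a\in A}R(C_{x,a})\otimes P_{x,a},\quad x\in X.$$
Since $(P_{x,a})_a$ is a projection-valued measure, $D_x$ is a contraction. We have $\|\Psi\|^2=\|\omega\|_1$ and
$$\langle D_x\Psi,\Psi\rangle=\sum_{a\in A}\Tr(\omega C_{x,a})\langle P_{x,a}\xi,\xi\rangle=1.$$

Let $x\neq x'$, $C\in M_d$ and $z\in\cl A$. Then
$$\big\langle(R(C)\otimes z)D_{x'}\Psi,D_x^*\Psi\big\rangle=\sum_{a,a'\in A}\Tr(C_{x,a}\omega C_{x',a'}C)\,\langle zP_{x',a'}\xi,P_{x,a}\xi\rangle.$$
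If $(x,a)$ and $(x',a')$ are distinguishable, the inner product on the right vanishes by Lemma \ref{l_orth}. Otherwise they are distinct and non-adjacent in $\Gamma(\cl G)$, and the trace vanishes. Hence Lemma \ref{l_tri} applies, for any ordering of $X$, and gives $|X|\leq\|\omega\|_1$.
\end{proof}

\noindent{\bf Remark.} A perfect $\qc$-strategy also yields
\begin{equation}\label{eq_theta}
\vartheta(\Gamma(\cl G))\geq|X|.
\end{equation}
Indeed, the vectors $P_{x,a}\xi$ are orthogonal for adjacent vertices, and their squared norms sum to $|X|$. It suffices to normalise the non-zero ones and apply (L2) to the subgraph they span. This is the known argument behind the Lov\'asz bound; compare \cite{beigi,cmss}.

\begin{corollary}\label{c_cap}
For every graph $G$,
$$\Theta^*_{\qc}(G)\leq\min\{\hh(G),\vartheta(G)\}\qquad\mbox{and}\qquad R^*_{\qc}(G)\geq\log\frac{|V(G)|}{\hh(G)}.$$
\end{corollary}

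\begin{proof}
Let $\cl G$ be the channel game for $m$ messages. If $i\neq j$ and $u\simeq v$, then $(i,u)$ and $(j,v)$ are distinguishable by the question $\{u,v\}$. Hence the map $(i,v)\mapsto v$ shows that $\Gamma(\cl G)\leq G$. By Theorems \ref{th_spec} and \ref{th_game}, $\alpha^*_{\qc}(G)\leq\hh(G)$. By (\ref{eq_theta}) and (L1), $\alpha^*_{\qc}(G)\leq\vartheta(G)$.

Now let $\cl G$ be the source game for $k$ messages. If $u$ and $v$ are adjacent, then $(u,c)$ and $(v,c)$ are distinguishable by the question $(c,\{u,v\})$. Sending $(v,c)$ to the vertex $v$ in the $c$-th copy of $G$, we see that $\Gamma(\cl G)\leq kG$. Thus $|V(G)|\leq\chi^*_{\qc}(G)\hh(G)$.

Both claims follow by applying these inequalities to $G^{\boxtimes\ell}$, since $\hh$ and $\vartheta$ are multiplicative.
\end{proof}

\section{Graphs of bounded capacity}\label{s_graphs}

We begin with two small counterexamples. Like those of Haemers \cite{haemers} for the Shannon capacity, they are strongly regular graphs with an eigenvalue of low multiplicity.

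\begin{example}\label{ex_srg}
Let $G$ be a strongly regular graph of degree $k$ on $N$ vertices, whose other eigenvalues are $t>0$ and $s<-1$, and let $d$ be the multiplicity of $s$. Project the standard basis onto the $s$-eigenspace and normalise. This gives unit vectors in $\bb{R}^d$, whose inner product for distinct non-adjacent vertices is $a=(-1-s)/(N-k-1)$. Proposition \ref{p_iso} therefore applies with $r=1$. On the other hand, (L3) for the adjacency matrix of $\overline G$ gives $\vartheta(G)\geq1+(N-k-1)/(1+t)$.

The McLaughlin graph has $(N,k,t,s,d)=(275,112,2,-28,22)$; see \cite{bvm}. Here $a=1/6$, and
$$\Theta^*_{\qc}(G)\leq\frac{133+4\sqrt{33}}5<31.2,\qquad\vartheta(G)\geq55.$$
The collinearity graph of the generalised quadrangle of order $(3,9)$ has $(N,k,t,s,d)=(112,30,2,-10,21)$. Here $a=1/9$, and
$$\Theta^*_{\qc}(G)\leq\frac{95+3\sqrt{21}}4<27.2,\qquad\vartheta(G)\geq28.$$
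\end{example}

To keep the capacity bounded while $\vartheta$ grows, we use isometries of large rank. Fix $n\in\bb{N}$, and let $\Lambda=GL_{n+2}(\bb{F}_2)$ act on $\bb{F}_2\oplus\bb{F}_2^n\oplus\bb{F}_2$. For $x,y\in\bb{F}_2^n$ and $z\in\bb{F}_2$, set
$$u(x,y,z)=\begin{pmatrix}1&y^{\mathsf T}&z\\0&I&x\\0&0&1\end{pmatrix},\qquad
w=\begin{pmatrix}0&0&1\\0&I&0\\1&0&0\end{pmatrix}.$$
The matrices $u(x,y,z)$ form a subgroup $U$ of $\Lambda$, with
\begin{equation}\label{eq_heis}
u(x,y,z)\,u(x',y',z')=u(x+x',\,y+y',\,z+z'+y\cdot x').
\end{equation}
The double coset $UwU$ is closed under inverses and does not contain the identity.

\begin{definition}
The graph $G_n$ has vertex set $\Lambda$, and $g\not\simeq h$ if and only if $g^{-1}h\in UwU$.
\end{definition}

Note that $G_n$ is a Cayley graph, and hence is vertex transitive.

\begin{lemma}\label{l_upper}
We have $\hh(G_n)\leq9+4\sqrt2$.
\end{lemma}

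\begin{proof}
Let $\pi$ be the permutation representation of $\Lambda$ on $\ell^2(\bb{F}_2^{n+2})$. Define an isometry $V:\ell^2(\bb{F}_2^n)\to\ell^2(\bb{F}_2^{n+2})$ by
$$Ve_p=\tfrac1{\sqrt2}\big(e_{(0,p,0)}+e_{(1,p,0)}\big),\qquad p\in\bb{F}_2^n.$$
The matrix $u(x,y,z)$ maps $(c,p,0)$ to $(c+y\cdot p,p,0)$, so $\pi(u)V=V$ for all $u\in U$. Also,
$$\pi(w)Ve_p=\tfrac1{\sqrt2}\big(e_{(0,p,0)}+e_{(0,p,1)}\big),$$
so $V^*\pi(w)V=\frac12I$. Hence the isometries $V_g=\pi(g)V$ satisfy $V_g^*V_h=\frac12I$ whenever $g^{-1}h\in UwU$. Proposition \ref{p_iso}, with $d/r=4$ and $a=1/2$, gives $\hh(G_n)\leq2(2+1/\sqrt2)^2=9+4\sqrt2$.
\end{proof}

For the lower bound on $\vartheta(G_n)$, we show that averaging over $UwU$ is almost a positive operator. In what follows, $\bb{E}$ denotes the expectation over pairs $(x,y)$, where $y$ is uniform in $\bb{F}_2^n$ and, given $y$, the vector $x$ is uniform in $y^\perp=\{x:y\cdot x=0\}$.

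\begin{lemma}\label{l_heis}
Let $\sigma$ be a unitary representation of $U$ on a finite dimensional space, and let $\Pi=|U|^{-1}\sum_{u\in U}\sigma(u)$. Then
$$\big\|\Pi-\bb{E}\,\sigma(u(x,y,1))\big\|\leq2^{(1-n)/2}.$$
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is irreducible. For the trivial representation the left hand side is zero. For all others $\Pi=0$, and we have to bound the norm of $S=\bb{E}\,\sigma(u(x,y,1))$.

By (\ref{eq_heis}), the group $U$ has the $2^{2n}$ characters
$$u(x,y,z)\mapsto(-1)^{b\cdot x+c\cdot y},\qquad b,c\in\bb{F}_2^n.$$
It also has the representation on $\ell^2(\bb{F}_2^n)$ given by
$$\sigma_0(u(x,y,z))e_p=(-1)^{z+y\cdot p}e_{p+x}.$$
The $2^{2n}$ unitaries $\sigma_0(u(x,y,1))$ are mutually orthogonal in the Hilbert--Schmidt inner product. They therefore span the full matrix algebra, and $\sigma_0$ is irreducible. Since $|U|=2^{2n}+(2^n)^2$, there are no other irreducible representations.

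Let $\sigma$ be the character indexed by $(b,c)\neq(0,0)$. The average of $(-1)^{b\cdot x}$ over $x\in y^\perp$ is $1$ if $b\in\{0,y\}$, and $0$ otherwise. Hence $S=0$ if $b=0$, and $|S|=2^{-n}$ if $b\neq0$.

Finally, let $\sigma=\sigma_0$. The probability $\nu(x,y)$ of any pair $(x,y)$ is at most $2^{1-2n}$. By orthogonality,
$$\|S\|^2\leq\Tr(S^*S)=2^n\sum_{x,y}\nu(x,y)^2\leq2^{1-n}. \qedhere$$
\end{proof}

\begin{lemma}\label{l_lower}
We have $\vartheta(G_n)\geq1+2^{(n-1)/4}$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the right regular representation of $\Lambda$, so that $(\sigma(h)f)(g)=f(gh)$ for $f\in\ell^2(\Lambda)$. Set
$$\Pi=|U|^{-1}\sum_{u\in U}\sigma(u),\qquad T=\Pi\sigma(w)\Pi.$$
Then $T$ is a real symmetric stochastic matrix, and $T_{g,h}=0$ unless $g^{-1}h\in UwU$. Its largest eigenvalue is $1$ and its trace is $0$, so it has a negative eigenvalue. By (L3), it suffices to show that every negative eigenvalue $\mu$ of $T$ satisfies $\mu^2\leq2^{(1-n)/2}$.

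Suppose that $y\cdot x=0$. Write $u=u(x,y,1)$ and $L=I+xy^{\mathsf T}$, and let $l=l(x,y)$ be the block diagonal matrix ${\rm diag}(1,L,1)$. Since $L^2=I$, we have $l\in\Lambda$. Moreover, $l$ normalises $U$, and so $\sigma(l)$ commutes with $\Pi$. Using $Lx=x$ and $y^{\mathsf T}L=y^{\mathsf T}$, we compute
$$u\,(lwu)=\begin{pmatrix}1&y^{\mathsf T}&1\\0&I&x\\0&0&1\end{pmatrix}
\begin{pmatrix}0&0&1\\0&L&x\\1&y^{\mathsf T}&1\end{pmatrix}
=\begin{pmatrix}1&0&0\\x&I&0\\1&y^{\mathsf T}&1\end{pmatrix}=wuw.$$
Since $\Pi\sigma(u)=\sigma(u)\Pi=\Pi$, it follows that
\begin{equation}\label{eq_bruhat}
\Pi\sigma(w)\sigma(u)\sigma(w)\Pi=\Pi\sigma(l)\sigma(w)\Pi=\sigma(l)T.
\end{equation}

Let $\Pi'=\bb{E}\,\sigma(u(x,y,1))$ and $C=\bb{E}\,\sigma(l(x,y))$. For fixed $y$, the map $x\mapsto l(x,y)$ is a group homomorphism on $y^\perp$, so the average of $\sigma(l(x,y))$ over $x\in y^\perp$ is an orthogonal projection. Hence $C\geq0$. Averaging (\ref{eq_bruhat}) and subtracting it from $T^2=\Pi\sigma(w)\Pi\sigma(w)\Pi$, we get
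$$T^2-CT=\Pi\sigma(w)(\Pi-\Pi')\sigma(w)\Pi.$$
By Lemma \ref{l_heis}, $\|T^2-CT\|\leq2^{(1-n)/2}$. If $f$ is a unit vector with $Tf=\mu f$ and $\mu<0$, then
$$\mu^2\leq\mu^2-\mu\langle Cf,f\rangle=\langle(T^2-CT)f,f\rangle\leq2^{(1-n)/2}. \qedhere$$
\end{proof}

\begin{theorem}\label{th_main}
For every $n\in\bb{N}$,
$$\Theta^*(G_n)\leq\Theta^*_{\qc}(G_n)\leq9+4\sqrt2\qquad\mbox{and}\qquad\vartheta(G_n)\geq1+2^{(n-1)/4}.$$
In particular, there is no function $\varphi$, bounded on bounded sets, such that $\vartheta(G)\leq\varphi(\Theta^*(G))$ for every graph $G$.
\end{theorem}

\begin{proof}
Combine Corollary \ref{c_cap} with Lemmas \ref{l_upper} and \ref{l_lower}.
\end{proof}

\section{Combinations of channels and source coding}\label{s_cons}

The equality $\Theta^*=\vartheta$ would have made the capacity multiplicative under $\boxtimes$, which describes parallel use of two channels. It would also have made it additive under $\sqcup$, which describes a choice between two channels. Both properties fail by arbitrarily large factors. As in the classical results of Haemers \cite{haemers} and Alon \cite{alon}, the reason is that two different upper bounds can be applied to a graph and to its complement.

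\begin{corollary}\label{c_add}
Let $\xx\in\{{\rm q},{\rm qs},{\rm qa},\qc\}$. Neither of the ratios
$$\frac{\Theta^*_{\xx}(G\boxtimes H)}{\Theta^*_{\xx}(G)\,\Theta^*_{\xx}(H)}\qquad\mbox{and}\qquad\frac{\Theta^*_{\xx}(G\sqcup H)}{\Theta^*_{\xx}(G)+\Theta^*_{\xx}(H)}$$
is bounded as $G$ and $H$ range over all graphs.
\end{corollary}

\begin{proof}
Let $N=|V(G_n)|$ and $t=\vartheta(G_n)$, so that $\vartheta(\overline{G_n})=N/t$ by (L1). The diagonal is an independent set in $G_n\boxtimes\overline{G_n}$, so $\alpha(G_n\boxtimes\overline{G_n})\geq N$. By Corollary \ref{c_cap} and Lemma \ref{l_upper},
$$\Theta^*_{\xx}(G_n)\leq15\qquad\mbox{and}\qquad\Theta^*_{\xx}(\overline{G_n})\leq N/t.$$
For $G=G_n$ and $H=\overline{G_n}$, the first ratio is therefore at least $t/15$.

Next, let $k=\lceil N/t\rceil$, and note that $k\leq2N/t$. Take $G=kG_n$ and $H=15\,\overline{G_n}$. Since $\hh$ and $\vartheta$ are additive, both $\Theta^*_{\xx}(G)$ and $\Theta^*_{\xx}(H)$ are at most $15k$. The graph $(G\sqcup H)^{\boxtimes2}$ contains $30k$ copies of $G_n\boxtimes\overline{G_n}$ with no edges between them. Hence
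$$\Theta^*_{\xx}(G\sqcup H)^2\geq30kN\geq15k^2t,$$
and the second ratio is at least $\sqrt{t/60}$. By Lemma \ref{l_lower}, $t\to\infty$ as $n\to\infty$.
\end{proof}

The same graphs show that the bound $R^*_{\rm q}(G)\geq\log\vartheta(\overline G)$ of \cite{bblps} can be far from tight.

\begin{corollary}\label{c_source}
For every $n\in\bb{N}$,
$$R^*_{\rm q}(G_n)\geq R^*_{\qc}(G_n)>\log|V(G_n)|-4,$$
whereas $\log\vartheta(\overline{G_n})<\log|V(G_n)|-(n-1)/4$.
\end{corollary}

\begin{proof}
The first statement follows from Corollary \ref{c_cap} and Lemma \ref{l_upper}, since $9+4\sqrt2<16$. The second follows from (L1) and Lemma \ref{l_lower}.
\end{proof}

Thus, for the source $G_n$, entanglement saves fewer than four bits per symbol compared with sending the symbol itself.

\medskip

\noindent{\bf Remark.} The parameters $\hh$ and $\vartheta$ are incomparable. By Theorem \ref{th_spec}, we have $\hh(G)\hh(\overline G)\geq\alpha(G\boxtimes\overline G)\geq|V(G)|$ for every graph $G$. Hence $\hh(\overline{G_n})/\vartheta(\overline{G_n})\geq\vartheta(G_n)/15$, which tends to infinity. We do not know whether the entangled chromatic number $\chi^*_{\rm q}(G)$ is bounded by a function of $\vartheta(\overline G)$.

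\end{document}
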